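# Long covers for amenable actions of CAT(0)-groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every amenable action of a finite dimensional CAT(0)-group on a compact space admits arbitrarily long equivariant covers of uniformly bounded dimension with virtually abelian isotropy. In particular, such covers exist for a genuine action on a compact contractible space.

## Introduction

### Long covers

Let $G$ be a finitely generated group, $B_r$ the closed $r$-ball of a word metric, and $\mathcal F$ a family of subgroups. A subset $U$ of a $G$-space is an *$\mathcal F$-subset* if every translate $gU$ is equal to or disjoint from $U$, and $\{g\mid gU=U\}\in\mathcal F$. A collection of subsets has *dimension* at most $N$ if no point lies in more than $N+1$ of them.

**Definition.** Let $G$ act on a compact Hausdorff space $Z$, and diagonally on $G\times Z$.

1. The action is *amenable* if for all $r,\varepsilon>0$ there is a continuous map $m\colon Z\to\operatorname{Prob}(G)$ with $\|m(sz)-s\,m(z)\|_1\le\varepsilon$ for all $s\in B_r$ and $z\in Z$.
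2. The action is *$N$-$\mathcal F$-amenable* if for every $r$ there is a $G$-invariant cover of $G\times Z$ by open $\mathcal F$-subsets, of dimension at most $N$, such that every set $gB_r\times\{z\}$ lies in a member.

If $\mathcal F$ consists of amenable groups, the second property implies the first [GWY]. The extra content of the second property is that $N$ does not depend on $r$.

Such covers are the geometric input in the proof of the Borel Conjecture for hyperbolic groups by Bartels and Lück [BL1], where $Z$ is the compactified Rips complex [BLR]. The same paper treats *finite dimensional CAT(0)-groups*, that is, groups acting properly, cocompactly and isometrically on a CAT(0)-space of finite covering dimension. For these the action on the visual compactification need not be amenable, as $F_2\times\mathbb Z$ shows. Bartels and Lück use homotopy actions on large balls instead [BL1, BL2]. Bartels [B1] observes that long covers for genuine actions would imply that CAT(0)-groups have finite asymptotic dimension, and expects their construction to be difficult or impossible.

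We show that amenability is the only obstruction. Let $\mathcal{VA}b$ be the family of virtually abelian subgroups.

**Theorem A.** *Let $G$ be a finite dimensional CAT(0)-group. There is a number $N$ such that every amenable action of $G$ on a compact Hausdorff space is $N$-$\mathcal{VA}b$-amenable.*

The space may be infinite dimensional. The action of $\mathbb Z^2$ on a point shows that virtually cyclic isotropy does not suffice. Theorem A is the case $Z'=\mathrm{pt}$ of the following result.

**Theorem B.** *Let $G$ act properly, cocompactly and isometrically on a CAT(0)-space $X$ of finite dimension. Let $Z$ be a compact Hausdorff space with an amenable $G$-action. Let $\pi\colon Z\to Z'$ be a continuous $G$-map to a compact metrizable $G$-space of finite dimension. Let $\mathcal F$ be the family of virtually abelian subgroups that fix a point of $Z'$.*

*Then the action on $Z$ is $N$-$\mathcal F$-amenable, where $N$ depends only on $\dim X$ and $\dim Z'$.*

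### Some consequences

**Corollary.** *Let $G$ be a finite dimensional CAT(0)-group.*

1. *$G$ has an $N$-$\mathcal{VA}b$-amenable affine action on a compact convex metrizable set.*
2. *Every free amenable action of $G$ on a finite dimensional compact metrizable space $Z$ has finite dynamic asymptotic dimension, and $C(Z)\rtimes_rG$ has finite nuclear dimension.*
3. *The orbit equivalence relation of every free amenable action of $G$ on a compact metrizable space is hyperfinite.*
4. *$G$ has finite asymptotic dimension.*

Assertion (4) requires long covers for just one zero-dimensional space, which one is free to choose. Assertion (1) lies at the other extreme. There every virtually abelian subgroup has a fixed point, so infinite isotropy cannot in general be avoided. Theorem A also applies to the action of a cocompact lattice in a semisimple Lie group on the full flag manifold, in any rank.

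The results have two limitations. The space in (1) is in general infinite dimensional, so we do not obtain the controlled domination required in [BL1, Definition 1.8], and we claim no new case of the Borel Conjecture. The proof also gives no bound on diameters, and hence says nothing about Assouad–Nagata dimension.

### Earlier work

Long covers for particular actions were constructed for hyperbolic groups [BLR], relatively hyperbolic groups [B2] and mapping class groups [BB]. Nicas and Rosenthal [NR, Section 5] proposed such covers as an approach to the asymptotic dimension of CAT(0)-groups. Finiteness of the asymptotic dimension is known for finite dimensional CAT(0) cube complexes [W], and the general question is recorded as open in [BCGO]. For boundary actions of hyperbolic groups, finite Borel asymptotic dimension is due to Naryshkin and Vaccaro [NV].

It was proved recently in [Iso] that CAT(0)-groups have property A, and therefore possess amenable actions. We need this only for assertions (1) and (4) of the Corollary, and we include a short proof in the appendix.

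### Outline of the proof

We start with the map $G\times Z\to X$, $(g,z)\mapsto gx_0$, and modify it a bounded number of times. The aim is to send each set $gB_r\times\{z\}$ close to a flat.

In each step we choose convex functions adapted to the present images. These local choices need not be compatible with each other. Amenability lets us average them into a slowly varying convex function, and we apply its resolvent in the sense of Jost [J]. On each new image one of the chosen functions is then almost affine.

We first use distance functions. If a Busemann function is affine on a convex set, then that set embeds in a product with one more Euclidean factor. This can happen at most $\dim X$ times, so the images become Euclidean. The induction is modelled on the work of Adams–Ballmann [AB] and Caprace–Lytchak [CL] on amenable groups of isometries.

We then use the distance to the boundary of a Euclidean convex set. Either the dimension of the image drops, or the image lies in a complete flat that is determined by the data. In the second case we pull back a long thin cover of the space of flats.

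## 1. Hulls

*Summary.* We attach convex subsets of $X$ to sequences of maps $G\times Z\to X$, and state the two results from which Theorem B follows.

**Convention 1.1.** Let $G,X,Z,Z',\pi,\mathcal F$ be as in Theorem B, and put $n=\dim X$. The space $X$ is proper. Fix $x_0\in X$. For $a=(g,z)\in G\times Z$ and $h\in G$ put $ah=(gh,z)$. This right action commutes with the diagonal action.

Limits are taken along a fixed non-principal ultrafilter, and "most $i$" means all $i$ in a member of it. We write $\operatorname{conv}$ for the closed convex hull and $d_H$ for the Hausdorff distance.

We use the following standard facts; see [BH] and [S, Section 2].

- Neighborhoods of convex sets are convex. So if each point of a set is moved by at most $\eta$, its closed convex hull moves by at most $\eta$ in $d_H$.
- By cocompactness, a pointed ultralimit of closed convex subsets of $X$ is isometric to a closed convex subset of $X$.
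- Any four points of a CAT(0)-space satisfy
$$d(u',p)^2+d(u,p')^2-d(u,p)^2-d(u',p')^2\le 2\,d(u,u')\,d(p,p').\tag{1.2}$$
- If $m$ is the midpoint of $y,y'$ and $m'$ is the midpoint of $w,w'$, then
$$d(m,m')^2\le\tfrac12d(y,w)^2+\tfrac12d(y',w')^2-\tfrac14\big(d(y,y')-d(w,w')\big)^2.\tag{1.3}$$

**Definition 1.4 (Hull).** A *$\lambda$-map* is a continuous $G$-map $P\colon G\times Z\to X$ with $d(P(a),P(ah))\le\lambda|h|$ for all $a$ and $h$, where $|h|$ is the word length.

Let $(P_i)_{i\ge1}$ be $\lambda$-maps for a fixed $\lambda$. A sequence $a_i\in G\times Z$ is *centered* if the points $P_i(a_i)$ form a bounded sequence. Its *hull* is
$$\operatorname{conv}\{\lim_iP_i(a_ih)\mid h\in G\}\subseteq X.$$

By cocompactness, any sequence can be centered by translating its terms by elements of $G$.

**Definition 1.5 (Type).** Let $\mathcal C$ be a class of CAT(0)-spaces closed under isometries and under passage to non-empty closed convex subsets. Let $P_i$ be $\lambda$-maps for a fixed $\lambda$, and let $A_i\subseteq G\times Z$ be non-empty, closed and $G$-invariant. The sequence $(P_i,A_i)$ has *type $\mathcal C$* if the hull of every centered sequence $a_i\in A_i$ belongs to $\mathcal C$.

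Let $\mathcal E_d$ be the class of spaces isometric to non-empty closed convex subsets of $\mathbb R^d$. Call a collection of subsets of $G\times Z$ *$r$-long on $A$* if for every $a\in A$ some member contains $aB_r$.

**Theorem 1.6.** *There is a sequence $(P_i,G\times Z)$ of type $\mathcal E_n$.*

**Theorem 1.7.** *There is $N_0$, depending only on $n$ and $\dim Z'$, with the following property. Let $0\le d\le n$, let $(P_i,A_i)$ have type $\mathcal E_d$, and let $r>0$. Then for some $i$ there is a $G$-invariant collection of open $\mathcal F$-subsets of $G\times Z$ that is $r$-long on $A_i$ and has dimension less than $(d+1)(N_0+1)$.*

The next lemma passes from limits back to individual maps.

**Lemma 1.8.** *Let $(P_j,A_j)$ have type $\mathcal C$, and let $r,\eta>0$. There is $j$ such that for every $a\in A_j$ and every non-empty $T\subseteq B_r$ there is a compact convex set $C\subseteq X$ in $\mathcal C$ with $d_H(C,\operatorname{conv}P_j(aT))<\eta$.*

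*Proof.* Otherwise choose a counterexample $(a_j,T_j)$ for every $j$. The condition is $G$-invariant, so we may assume that $(a_j)$ is centered. For most $j$, the set $T_j$ equals a fixed set $T$.

The set $C=\operatorname{conv}\{\lim_jP_j(a_jh)\mid h\in T\}$ is a compact convex subset of the hull, so it belongs to $\mathcal C$. For most $j$ it has distance less than $\eta$ from $\operatorname{conv}P_j(a_jT)$. This is a contradiction. ∎

## 2. Proof of Theorem B and the Corollary modulo Theorems 1.6 and 1.7

*Summary.* We deduce the results stated in the introduction.

*Proof of Theorem B.* Apply Theorem 1.7 with $d=n$ to the sequence from Theorem 1.6. A collection that is $r$-long on $G\times Z$ is a cover. So we can take $N=(n+1)(N_0+1)-1$. ∎

Recall that an action on a compact space has *dynamic asymptotic dimension* at most $N$ if for each $r$ the space has an open cover $W_0,\dots,W_N$ with the following property. Only finitely many elements of $G$ are products $s_k\cdots s_1$ with $s_j\in B_r$ for which some sequence $z,s_1z,\dots,s_k\cdots s_1z$ stays in one $W_l$.

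We use three published results.

- A free $N$-$\{1\}$-amenable action has dynamic asymptotic dimension at most $N$ [GWY, Section 4].
- For a free action of finite dynamic asymptotic dimension on a finite dimensional compact metrizable space, the crossed product has finite nuclear dimension [GWY, Section 8].
- If a free Borel action admits Borel covers as above, with $N$ fixed, then its orbit equivalence relation is hyperfinite [CJMST].

*Proof of the Corollary.* (1) Since $G$ has property A, its action on $\beta G$ is amenable [HR]. Countably many maps $m$ witness this, and they factor through a metrizable $G$-quotient $Z$. As in [H], the maps $\theta\mapsto\int m\,d\theta$ show that the action on $\operatorname{Prob}(Z)$ is amenable. Apply Theorem A.

(2) Apply Theorem B with $Z'=Z$. Then $\mathcal F=\{1\}$.

(3) Let $\widetilde Z$ be the Stone space of the Boolean algebra generated by a countable $G$-invariant basis of $Z$. It is compact, metrizable and zero-dimensional. Sending an ultrafilter to its limit defines a continuous $G$-map $\widetilde Z\to Z$, so the action on $\widetilde Z$ is free and amenable. Sending a point to the ultrafilter of sets containing it defines a Borel $G$-map $Z\to\widetilde Z$. Pull back the covers of $\widetilde Z$ given by (2).

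(4) Take $Z$ from the proof of (1) and form $\widetilde Z$. Its product with a free Cantor $G$-space, which exists by [HM], satisfies the hypothesis of (2). Fix a point $z$ of the product, and color $g\in G$ by an index $l$ with $g^{-1}z\in W_l$. Monochromatic chains with steps of length at most $r$ then have uniformly bounded diameter. ∎

## 3. Averaging convex functions

*Summary.* This section contains the only use of amenability in the proof of Theorem B. Given convex functions on the members of a class, we construct new maps such that a limit of these functions is affine on each new hull.

By compactness of $Z$, the maps $m$ in the definition of amenability can be taken to have all their values supported in one finite set. Put $\mu_{(g,z)}=g\,m(g^{-1}z)$. For every $i\ge1$ we obtain in this way an integer $r_i\ge i$ and a continuous $G$-map $\mu^i\colon G\times Z\to\operatorname{Prob}(G)$ with
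$$\operatorname{supp}\mu^i_{(g,z)}\subseteq gB_{r_i},\qquad \|\mu^i_a-\mu^i_{ah}\|_1\le i^{-4}\quad\text{for }h\in B_i.$$

From a sequence of type $\mathcal C$, Lemma 1.8 lets us select terms $(P_i,A_i)$ with the following property.

> **(3.1)** For all $a\in A_i$ and all non-empty $T\subseteq B_{4r_i}$, the set $\operatorname{conv}P_i(aT)$ has Hausdorff distance less than $1/i$ from a compact convex subset of $X$ that belongs to $\mathcal C$.

A *model* is a pair $(C,\gamma)$, where $C\subseteq X$ is non-empty, closed and convex, and $\gamma\colon C\to\mathbb R$ is convex and 1-Lipschitz. The group $G$ acts on the set of models.

Suppose $(C_i,\gamma_i)$ are models and $c_i\in C_i$ is a bounded sequence. Put
$$C_\infty=\{x\mid\lim d(x,C_i)=0\},\qquad \gamma_\infty(x)=\lim\big(\gamma_i(x_i)-\gamma_i(c_i)\big),$$
where $x_i\in C_i$ tends to $x$. The function $\gamma_\infty$ is independent of the choices up to an additive constant.

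**Proposition 3.2.** *Let $P_i$ be $\lambda$-maps and $A_i$ closed invariant sets satisfying (3.1). Let $\mathcal M$ be a $G$-invariant set of models in which every compact convex subset of $X$ belonging to $\mathcal C$ occurs. Then there are $(\lambda+2)$-maps $Q_i$ with the following property.*

*Let $a_i\in A_i$ be centered for $(Q_i)$, with hull $H$. Then there are $h_i\in B_{r_i}$ and $(C_i,\gamma_i)\in\mathcal M$ such that:*

1. *$d_H\big(C_i,\operatorname{conv}P_i(a_ih_iB_{r_i})\big)<1/i$;*
2. *$H\subseteq C_\infty$;*
3. *$\gamma_\infty$ is affine along every geodesic in $H$.*

*Proof.* **Local choices.** Fix $i$. Say that a model $(C,\gamma)$ *fits* $b\in G\times Z$ if
$$d_H(C,\operatorname{conv}P_i(bB_{r_i}))<1/i.$$
This is an open condition on $b$.

The set $Z_i=\{z\mid(e,z)\in A_iB_{r_i}\}$ is compact. By (3.1) it is covered by finitely many open sets $W_1,\dots,W_q$ with models $M_1,\dots,M_q\in\mathcal M$ such that $M_l$ fits $(e,z)$ for all $z\in W_l$. Put $W_0=Z\setminus Z_i$ and $M_0=(X,0)$. Choose a partition of unity $(\varphi_l)$ subordinate to $W_0,\dots,W_q$.

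For $a=(g,z)$ define a finitely supported probability measure on the set of models by
$$\nu_a=\sum_{k\in G}\sum_{l=0}^q\mu^i_a(k)\,\varphi_l(k^{-1}z)\,\delta_{kM_l}.$$
It is continuous and equivariant in $a$, and $\|\nu_a-\nu_{ah}\|_1\le i^{-4}$ for $h\in B_i$.

If $a\in A_i$, the terms with $l=0$ vanish. Every model $(C,\gamma)$ in the support of $\nu_a$ then belongs to $\mathcal M$ and fits some point of $aB_{r_i}$. In particular,
$$d(P_i(a),C)<1/i.\tag{3.3}$$

**Definition of $Q_i$.** For a model $(C,\gamma)$ put
$$\tilde\gamma(x)=\inf_{c\in C}\big(\gamma(c)+d(x,c)\big).$$
This is a 1-Lipschitz extension of $\gamma$ to $X$. It is convex because the expression under the infimum is jointly convex in $(x,c)$. Define
$$\Phi_a(x)=\int\big(\tilde\gamma(x)+i^2d(x,C)\big)\,d\nu_a(C,\gamma)+\frac{d(x,P_i(a))^2}{2i}.$$
This function is continuous and tends to infinity at infinity, so it has a minimizer $u$. The CAT(0) inequality along the geodesic from $u$ to $w$ gives
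$$\Phi_a(w)-\Phi_a(u)\ge\frac{d(u,w)^2}{2i}.\tag{3.4}$$
So $u$ is unique. Put $Q_i(a)=u$. The map $Q_i$ is equivariant.

Let $a'$ be another point. Put $u'=Q_i(a')$ and $D=d(u,u')$. The integrands are $(1+i^2)$-Lipschitz, so (1.2) yields
$$\big[\Phi_a(u')-\Phi_a(u)\big]+\big[\Phi_{a'}(u)-\Phi_{a'}(u')\big]\le D\Big((1+i^2)\|\nu_a-\nu_{a'}\|_1+\frac{d(P_i(a),P_i(a'))}{i}\Big).$$
By (3.4), each bracket is at least $D^2/2i$. Hence
$$D\le d(P_i(a),P_i(a'))+i(1+i^2)\|\nu_a-\nu_{a'}\|_1.$$
Thus $Q_i$ is continuous. Taking $a'=as$ for generators $s$ shows that it is a $(\lambda+2)$-map. For $h\in B_i$ the same inequalities give
$$\Phi_a(Q_i(ah))-\min\Phi_a\le\frac{(\lambda|h|+2)^2}{i}.\tag{3.5}$$

**Passage to the limit.** Let $a_i\in A_i$ be centered for $(Q_i)$. Write $\Phi_i$ and $\nu_i$ for the function and the measure constructed at stage $i$ for the point $a_i$.

Call a bounded sequence $(u_i)$ *minimizing* if $\lim(\Phi_i(u_i)-\min\Phi_i)=0$. Let $S$ be the set of limits of minimizing sequences. Since the $\Phi_i$ are convex, $S$ is convex. By (3.5), its closure contains $H$.

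Let $(u_i)$ be minimizing and put $D_i=d(u_i,P_i(a_i))$. We have $\Phi_i(u_i)\le\Phi_i(P_i(a_i))+o(1)$. Together with (3.3) this gives
$$i^2\int d(u_i,C)\,d\nu_i\le D_i-\frac{D_i^2}{2i}+i+o(1)\le\frac{3i}{2}+o(1).$$
Therefore
$$\lim\int d(u_i,C)\,d\nu_i=0.\tag{3.6}$$

For a convex function $f$ and points $u,v$ with midpoint $m$, put
$$J_f(u,v)=\tfrac12\big(f(u)+f(v)\big)-f(m)\ge0.$$
If $(u_i)$ and $(v_i)$ are minimizing, then $\lim J_{\Phi_i}(u_i,v_i)=0$. All summands of $\Phi_i$ are convex, so
$$\lim\int J_{\tilde\gamma}(u_i,v_i)\,d\nu_i=0.\tag{3.7}$$

Choose minimizing sequences $(u^k_i)_i$, for $k\ge1$, whose limits are dense in $S$. Put
$$\epsilon_i(C,\gamma)=\sum_k2^{-k}\min\{1,d(u^k_i,C)\}+\sum_{k,l}2^{-k-l}\min\{1,J_{\tilde\gamma}(u^k_i,u^l_i)\}.$$
By (3.6) and (3.7), $\lim\int\epsilon_i\,d\nu_i=0$. Choose $(C_i,\gamma_i)$ in the support of $\nu_i$ at which $\epsilon_i$ is at most its mean.

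This model fits some $a_ih_i$ with $h_i\in B_{r_i}$, which is assertion (1). Every term of $\epsilon_i(C_i,\gamma_i)$ tends to zero. The first sum shows that $C_\infty$ contains the closure of $S$. The second shows that $J_{\gamma_\infty}$ vanishes on that closure. Assertions (2) and (3) follow. ∎

## 4. Proof of Theorem 1.6

*Summary.* We apply Proposition 3.2 to distance functions transverse to a Euclidean factor. Each application either produces one more Euclidean factor or makes the hull Euclidean.

Consider products $Y\times\mathbb R^k$ that are isometric to closed convex subsets of $X$. Let $\mathcal P_k$ be the class of spaces isometric to non-empty closed convex subsets of such products.

The constant sequence $P_i(g,z)=gx_0$ has type $\mathcal P_0$. Since $\dim X=n$, the class $\mathcal P_{n+1}$ is empty. So Theorem 1.6 follows from the next result by induction.

**Proposition 4.1.** *Let $0\le k\le n$. If there is a sequence $(P_i,G\times Z)$ of type $\mathcal P_k\cup\mathcal E_n$, then there is a sequence $(Q_i,G\times Z)$ of type $\mathcal P_{k+1}\cup\mathcal E_n$.*

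*Proof.* Put $\psi(t)=\sqrt{1+t^2}$. Let $\mathcal M$ consist of the following models:

- all $(C,0)$ with $C\in\mathcal E_n$;
- all $(C,\gamma)$ for which there are an isometric embedding $C\subseteq Y\times\mathbb R^k$ as above and a point $o\in Y$ with $\gamma(y,v)=\psi(d(y,o))$.

Arrange (3.1), and let $Q_i$ be given by Proposition 3.2. Let $H$ be a hull for $(Q_i)$, with associated models $(C_i,\gamma_i)$. If most of them are of the first kind, then $C_\infty$, and hence $H$, belongs to $\mathcal E_n$.

Otherwise we have $C_i\subseteq Y_i\times\mathbb R^k$ and $o_i\in Y_i$ for most $i$. Choose points $c_i\in C_i$ forming a bounded sequence in $X$. After a translation of $\mathbb R^k$ we may write $c_i=(y_i,0)$. Let $Y$ be the ultralimit of $(Y_i,y_i)$. Then $Y\times\mathbb R^k$ is isometric to a closed convex subset of $X$, and $C_\infty$ embeds isometrically in it. Let $K\subseteq Y$ be the projection of $H$. It is convex.

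**Case 1: $\lim d(y_i,o_i)<\infty$.** The points $o_i$ define a point $o\in Y$, and $\psi(d(\cdot,o))$ is affine on $K$. Let $y,y'\in K$ have midpoint $m$. The function $d(\cdot,o)$ is convex, and $\psi$ is increasing and strictly convex. Hence
$$d(y,o)=d(y',o)=d(m,o).$$
The CAT(0) inequality forces $y=y'$. Thus $K$ is a point and $H\in\mathcal E_k\subseteq\mathcal E_n$.

**Case 2: $\lim d(y_i,o_i)=\infty$.** Let $b\colon Y\to\mathbb R$ be the limit of the functions $d(\cdot,o_i)-d(y_i,o_i)$. It is convex and 1-Lipschitz. Since $\psi(t)-t\to0$ as $t\to\infty$, it is affine on $K$. For every $y\in K$, a limit of geodesics towards the $o_i$ gives a ray $c_y$ from $y$ with
$$b(c_y(t))=b(y)-t.$$

Let $y,y'\in K$ have midpoint $m$, and let $m_t$ be the midpoint of $c_y(t)$ and $c_{y'}(t)$. Since $b$ is convex on $Y$ and affine on $K$, we have $b(m_t)\le b(m)-t$. So $d(m,m_t)\ge t$. On the other hand, (1.3) gives
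$$d(m,m_t)^2\le t^2-\tfrac14\big(d(y,y')-d(c_y(t),c_{y'}(t))\big)^2.$$
It follows that
$$d(c_y(t),c_{y'}(t))=d(y,y')\qquad\text{for all }t\ge0.\tag{4.2}$$

Fix $y_*\in K$ and let $Y'$ be the ultralimit over $j$ of $(Y,c_{y_*}(j))$. For $y\in K$ the formula $\ell_y(t)=\lim_jc_y(j+t)$ defines a geodesic line in $Y'$. By (4.2) these lines are parallel, and $y\mapsto\ell_y(0)$ is an isometric embedding.

The union of all lines in $Y'$ parallel to $\ell_{y_*}$ is a closed convex set isometric to a product $Y''\times\mathbb R$ [BH, II.2.14]. Hence $H$ embeds isometrically in $Y''\times\mathbb R^{k+1}$. This product is a closed convex subset of $Y'\times\mathbb R^k$, which is isometric to a closed convex subset of $X$. So $H\in\mathcal P_{k+1}$. ∎

## 5. The space of flats

*Summary.* We cover the space of pointed flats by open sets that are long in the direction of the flats.

We use the following theorem of Bartels, which builds on [BLR, BL2, KR].

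**Theorem 5.1** ([B2, Theorem 1.1]). *Let $V$ be a countable discrete set with a proper $G$-action and a proper $G$-invariant metric. Let $\Xi$ be a separable metrizable $G$-space, and let $\mathcal Y\subseteq V\times\Xi$ be closed and $G$-invariant. Assume:*

1. *$\mathcal Y$ is finite dimensional.*
2. *There are $D$ and $R$ such that for all $\xi\in\Xi$ and $\alpha\ge R$, every $\alpha$-separated subset of $\{v\mid(v,\xi)\in\mathcal Y\}$ contained in a ball of radius $2\alpha$ has at most $D$ elements.*
3. *The isotropy group of $\xi$ belongs to $\mathcal F$ for all $(v,\xi)\in\mathcal Y$.*

*Then there is $N_0$, depending only on $\dim\mathcal Y$ and $D$, with the following property. For every $\alpha>0$ there is a $G$-invariant cover of $\mathcal Y$ by open $\mathcal F$-subsets, of dimension at most $N_0$, such that for every $(v,\xi)\in\mathcal Y$ some member contains $(B_\alpha(v)\times\{\xi\})\cap\mathcal Y$.*

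Let $\operatorname{Conv}(X)$ be the set of non-empty closed convex subsets of $X$, with the topology of locally uniform convergence of distance functions. It is locally compact, separable and metrizable. Let $\mathfrak F_d\subseteq\operatorname{Conv}(X)$ be the closed subspace of *$d$-flats*, that is, subsets isometric to $\mathbb R^d$.

**Lemma 5.2.** $\dim\mathfrak F_d\le(d+1)n$.

*Proof.* Fix $E_0\in\mathfrak F_d$ and $d+1$ affinely independent points in it. For all $E$ in some compact neighborhood $\mathcal N$ of $E_0$, their nearest point projections to $E$ are affinely independent. Dilate the resulting simplex in $E$ by the factor $k$ about its barycenter, and let $\theta_k(E)\in X^{d+1}$ be its tuple of vertices.

The map $\theta_k$ is continuous by the Arzelà–Ascoli theorem. The tuple $\theta_k(E)$ determines $\theta_l(E)$ for $l\le k$, and all these tuples together determine $E$. By compactness, the diameters of the fibers of $\theta_k\colon\mathcal N\to X^{d+1}$ tend to zero uniformly. So $\dim\mathcal N\le(d+1)n$. Countably many such $\mathcal N$ cover $\mathfrak F_d$. ∎

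Put
$$\Omega=X\times\operatorname{Conv}(X)\times Z',\qquad \Omega_d=\{(x,E,z')\in\Omega\mid E\in\mathfrak F_d,\ x\in E\}.$$

**Proposition 5.3.** *There is $N_0$, depending only on $n$ and $\dim Z'$, with the following property. For all $d\le n$ and $\alpha>0$ there is a $G$-invariant collection $\mathcal W$ of open $\mathcal F$-subsets of $\Omega$, of dimension at most $N_0$, such that for every $(x,E,z')\in\Omega_d$ some member contains*
$$\{(x',E,z')\mid x'\in E,\ d(x,x')\le\alpha\}.$$

*Proof.* Choose $\rho$ such that the closed $\rho$-balls about $Gx_0$ cover $X$. Let $V=G$ with the metric $d_V(g,h)=d(gx_0,hx_0)+1$ for $g\ne h$. Put
$$\Xi=\mathfrak F_d\times Z',\qquad \mathcal Y=\{(g,E,z')\mid d(gx_0,E)\le\rho\}.$$

We check the hypotheses of Theorem 5.1.

1. By Lemma 5.2, $\dim\mathcal Y\le(d+1)n+\dim Z'$.
2. Take $R=4\rho+2$. For $\beta\ge R$, a $\beta$-separated set in a $2\beta$-ball projects to a $\beta/2$-separated set in a $2\beta$-ball of $E$. So $D=9^d$ works.
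3. The stabilizer of $E$ acts properly and isometrically on $\mathbb R^d$, so it is virtually abelian. Hence the stabilizer of $(E,z')$ lies in $\mathcal F$.

Let $\mathcal U$ be the resulting cover for the radius $\alpha+2\rho+1$. For $U\in\mathcal U$ put
$$U'=\{(x,E,z')\in\Omega_d\mid(g,E,z')\in U\text{ whenever }d(gx_0,x)\le\rho\}.$$
For given $x$, the set of these $g$ is finite and non-empty, and it can only shrink under small perturbations of $x$. So $U'$ is open in $\Omega_d$. Moreover, a common point of several $U'$ yields a common point of the corresponding $U$. By the choice of radius, each set displayed in the proposition lies in some $U'$.

The action of $G$ on $\Omega$ is proper, so $\Omega$ has a compatible $G$-invariant metric [P]. Put
$$U^+=\{w\in\Omega\mid d(w,U')<d(w,\Omega_d\setminus U')\},$$
where the distance to the empty set is $\infty$. This is an open set containing $U'$.

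Suppose $w\in U_1^+\cap\dots\cap U_m^+$. Then some point of $\Omega_d$ is closer to $w$ than all the sets $\Omega_d\setminus U_j'$ are. That point lies in every $U_j'$. So $U_1,\dots,U_m$ have a common point.

The construction $U\mapsto U^+$ is equivariant. The non-empty sets $U^+$ are therefore $\mathcal F$-subsets, and they form the required collection. ∎

## 6. Proof of Theorem 1.7

*Summary.* We apply Proposition 3.2 to a function of the distance to the boundary. The points whose images are close to a complete flat are covered using Proposition 5.3. For the remaining points the hulls have smaller dimension.

We use induction on $d$, treating the case $d=0$ in the same argument. Let $(P_i,A_i)$ have type $\mathcal E_d$. Select terms so that (3.1) holds.

**The models.** Let $C\subseteq X$ be compact, convex and isometric to a subset of $\mathbb R^d$. For $c\in C$, let $\delta_C(c)$ be the distance from $c$ to the complement of $C$ in $\mathbb R^d$. This does not depend on the embedding. For $d\ge1$ the function $\delta_C$ is concave and 1-Lipschitz. For $d=0$ we set $\delta_C=\infty$.

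In either case $(C,e^{-\delta_C})$ is a model. Let $\mathcal M$ be the set of these models, and let $Q_i$ be the $(\lambda+2)$-maps from Proposition 3.2.

**The cover.** Define a continuous $G$-map $\Psi_i\colon G\times Z\to\Omega$ by
$$\Psi_i(a)=\big(Q_i(a),\ \operatorname{conv}P_i(aB_{3r_i}),\ \pi(z)\big),\qquad a=(g,z).$$
Let $\mathcal W$ be given by Proposition 5.3 for $\alpha=(\lambda+2)r$. Let $\mathcal U_i$ consist of the non-empty sets $\Psi_i^{-1}(W)$ with $W\in\mathcal W$. It is a $G$-invariant collection of open $\mathcal F$-subsets of dimension at most $N_0$. The set
$$A_i'=\{a\in A_i\mid\text{no member of }\mathcal U_i\text{ contains }aB_r\}$$
is closed and $G$-invariant. If some $A_i'$ is empty, we are done.

**Lemma 6.1.** *If all $A_i'$ are non-empty, then $d\ge1$ and $(Q_i,A_i')$ has type $\mathcal E_{d-1}$.*

*Proof.* Let $a_i=(g_i,z_i)\in A_i'$ be centered for $(Q_i)$, with hull $H$. Let $h_i$ and $C_i$ be given by Proposition 3.2. Choose a bounded sequence $c_i\in C_i$.

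Suppose first that $\lim\delta_{C_i}(c_i)=\infty$. Then $E=C_\infty$ is a $d$-flat containing $H$. Fix $h\in B_r$. For $i\ge r$ we have
$$h_iB_{r_i}\subseteq hB_{3r_i}\subseteq B_{4r_i}.$$
By the first inclusion and Proposition 3.2(1), the limit of the sets $\operatorname{conv}P_i(a_ihB_{3r_i})$ contains $E$. By the second inclusion and (3.1), this limit is isometric to a subset of $\mathbb R^d$. So it equals $E$. Consequently
$$\lim\Psi_i(a_ih)=(x_h,E,z'),$$
where $z'=\lim\pi(z_i)$, $x_h\in E$ and $d(x_h,x_e)\le(\lambda+2)r$.

These finitely many points lie in one member $W$ of $\mathcal W$. Since $W$ is open, $\Psi_i(a_iB_r)\subseteq W$ for most $i$. This contradicts $a_i\in A_i'$.

Therefore $\lim\delta_{C_i}(c_i)<\infty$, and in particular $d\ge1$. Embed $C_i$ in $\mathbb R^d$ with $c_i$ at the origin. In the limit we obtain $H\subseteq C_\infty\subseteq\mathbb R^d$. The functions $\delta_{C_i}$ converge to a finite concave function $\delta$ on $C_\infty$, and $e^{-\delta}$ is affine on $H$. Since $t\mapsto e^{-t}$ is decreasing and strictly convex, $\delta$ is constant on $H$.

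Assume that $H$ contains a closed Euclidean ball of radius $2s>0$ about a point $u$. For most $i$, the convex set $C_i$ then contains the closed $s$-ball about $u$. Move $u$ a distance $s$ towards a nearest point of the boundary of $C_i$. This lowers $\delta_{C_i}$ by exactly $s$. In the limit we obtain a point of $H$ at which $\delta$ equals $\delta(u)-s$, which is impossible.

So the convex set $H$ has empty interior in $\mathbb R^d$, and $H\in\mathcal E_{d-1}$. ∎

For $d=0$ the lemma shows that some $A_i'$ is empty. For $d\ge1$, either some $A_i'$ is empty or the induction hypothesis applies to $(Q_i,A_i')$. In the second case there are an index $i$ and a $G$-invariant collection of open $\mathcal F$-subsets that is $r$-long on $A_i'$ and has dimension less than $d(N_0+1)$. Its union with $\mathcal U_i$ is $r$-long on $A_i$ and has dimension less than $(d+1)(N_0+1)$. This proves Theorem 1.7. ∎

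## Appendix A. Property A

*Summary.* The following statement is proved in [Iso]. We give a direct argument based on the product estimate for Hellinger affinities that goes back to Kakutani.

**Proposition A.1.** *For all $L\ge1$ and $\varepsilon>0$ there are $R>0$ and probability measures $\mu_x$ on $G$, for $x\in X$, such that $\mu_x$ is supported in $\{g\mid d(gx_0,x)\le2R\}$ and $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $d(x,y)\le L$. In particular, $G$ has property A.*

*Proof.* Rescale $X$ so that the closed unit balls about $Gx_0$ cover it. For $w\in X$, let $\alpha(w)\in\ell^2(G)$ be the normalization of the vector $g\mapsto\max\{0,2-d(w,gx_0)\}$. The map $\alpha$ is $M$-Lipschitz for some $M$.

Let $R\ge4L+12$. Let $\theta(t)$ be $0$ for $t\le R$, be $\pi/2$ for $t\ge2R$, and be linear in between.

For $x\in X$ consider the following Markov chain on $G$. In state $v$, put $t=d(vx_0,x)$ and stop with probability $\cos^2\theta(t)$. Otherwise let $w$ be the point of $[vx_0,x]$ at distance $3$ from $vx_0$, and move to $u$ with probability $\alpha(w)_u^2$. Each move lowers $t$ by at least $1$. So the chain stops, and it does so in a state with $t<2R$. Let $\mu^v_x$ be the law of the final state when the chain starts at $v$. Put $\mu_x=\mu_x^e$.

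Let $d(x,y)\le L$. The square roots of the transition probabilities form a unit vector
$$\tau_x(v)=\big(\cos\theta(t),\ \sin\theta(t)\,\alpha(w)\big).$$
If $t\le R-L$, the chains for $x$ and $y$ both stop at $v$. Otherwise $t>R/2$. The two points $w$ are then within $6L/t$ of each other, by convexity of the metric. The two values of $\theta$ differ by at most $5L/t$. Hence
$$\|\tau_x(v)-\tau_y(v)\|\le M'L/t,\qquad M'=5+6M.$$

Put $\beta(v)=\sum_u\sqrt{\mu^v_x(u)\mu^v_y(u)}$. Conditioning on the first step and applying the Cauchy–Schwarz inequality gives
$$1-\beta(v)\le\tfrac12\|\tau_x(v)-\tau_y(v)\|^2+\max_u\big(1-\beta(u)\big).$$
Here $u$ runs over the possible successors of $v$ in the chain for $x$, and the maximum is $0$ if there are none. By induction,
$$1-\beta(e)\le\tfrac12(M'L)^2\sum_{k\ge0}(R/2+k)^{-2}\le\frac{2(M'L)^2}{R}.$$
Thus $\|\mu_x-\mu_y\|_1\le2\sqrt{2(1-\beta(e))}\le4M'L/\sqrt R$, which is at most $\varepsilon$ for large $R$. ∎
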